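\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\ww}{w\bar w}
\newcommand{\nh}{\nabla^{\mathsf h}}
\newcommand{\nv}{\nabla^{\mathsf v}}
\newcommand{\Lh}{\Delta^{\mathsf h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[A birational obstruction to nonnegative curvature]{Rationally connected manifolds with no birational model of nonnegative holomorphic sectional curvature}
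\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact K\"ahler manifold with positive holomorphic sectional curvature is rationally connected, and the converse holds for surfaces. We show that in higher dimensions the converse fails even up to birational equivalence. In dimension $28$ and in every dimension at least $36$, we exhibit a rationally connected Mori fiber space over $\PP^1$ such that no smooth birational model of it carries a K\"ahler metric with nonnegative holomorphic sectional curvature. The proof combines Tian's $\alpha$-invariant of the fiber with a Bochner formula in the horizontal direction and a version of Baernstein's star function.
\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Yau asked how positive holomorphic sectional curvature ($H>0$ for short) of a compact K\"ahler manifold is related to rational connectedness, to rationality, and to blowing up; see \cite[Problem 47]{Yau82} and \cite[Problem 67]{Yau93}. By Heier--Wong \cite{HW} and X.~Yang \cite{Yang}, such a manifold is projective and rationally connected. S.~Zhang \cite{SZhang} recently proved the converse in dimension two.

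In higher dimensions the smooth models of one birational class have very different K\"ahler cones, so the natural form of the converse is birational. Is every rationally connected manifold \emph{birational} to a K\"ahler manifold with $H>0$? Our main theorem answers this in the negative.

\begin{theorem}\label{main}
Let $n=28$ or $n\ge 36$. There exists a rationally connected projective manifold of dimension $n$ such that no compact complex manifold bimeromorphic to it admits a K\"ahler metric with nonnegative holomorphic sectional curvature.
\end{theorem}

The examples are explicit. Choose integers
\[
k\ge 17,\quad k\equiv 2 \pmod 3,\qquad l\ge 11,\quad l\equiv 1\pmod 5,
\]
and put $d=5k+6l-1$, a multiple of $15$. Consider the weighted hypersurface
\begin{equation}\label{defF}
F=\Big\{z^2=\sum_{i=1}^k x_i^{2d/5}+\sum_{j=1}^l y_j^{d/3}\Big\}\subset
\PP(\underbrace{5,\dots,5}_{k},\underbrace{6,\dots,6}_{l},d).
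\end{equation}
For an even integer $N\ge 6$, let $\Gamma_N$ be the smooth projective curve $\zeta^2=w^N-1$. The involution $\iota$ of $F\times\Gamma_N$ changes the signs of $x_1,x_2,x_3$ and $\zeta$. We set
\begin{equation}\label{defY}
Y_N=(F\times\Gamma_N)/\iota .
\end{equation}
This variety has dimension $n=k+l$, and $w$ makes it a Mori fiber space over $\PP^1$.

\begin{theorem}\label{main2}
The variety $Y_N$ is rationally connected. There exists $N_0$, depending only on $k$ and $l$, such that for every even $N\ge N_0$, no compact complex manifold bimeromorphic to $Y_N$ admits a K\"ahler metric with $H\ge0$.
\end{theorem}

The fibers of $Y_N\to\PP^1$ over the $N$-th roots of unity have multiplicity two. If this were so on a smooth model, the Schwarz lemma would prove the theorem. However, on a smooth model every fiber has a reduced component \cite{GHS}, and a K\"ahler class may put almost all of the volume on the reduced components. We have no control over the model, the class, or the degree to which the metric is collapsed. The proof deals with this in three steps.

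\begin{enumerate}[label=(\Roman*)]
\item The $\alpha$-invariant \cite{Tian} of $F$ is larger than $2$. Together with nonnegative scalar curvature, this prevents the metric on the fibers from degenerating, as long as the base is not much smaller than the fiber (Proposition \ref{propQ}). The function we use combines the volume ratio and the potential, as in Chen--Cheng \cite{CC}. The condition on $F$ is a strong form of Pukhlikov's divisorial canonicity \cite{Puk}.

\item When $H\ge0$, the function $\log|dw|^2$ is subharmonic for a horizontal Laplacian. This is a form of the Bochner formula behind \cite{Yang,Ni,ZZ}. We use it to define a family of subharmonic functions on the base, modeled on Baernstein's star function \cite{Bae}, with total mass independent of $N$ (Proposition \ref{propL}). For large $N$ they have very little mass near one of the double fibers.

\item Near that fiber, nondegeneracy at one scale forces the base to have a definite area at that scale (Proposition \ref{proparea}). This in turn gives nondegeneracy at a smaller scale (Proposition \ref{propdecay}). Iterating, we find that the base has infinite area, which is absurd.
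\end{enumerate}

\subsection{Relations to recent work on positive curvature}

Brown \cite{Brown} proved that positive scalar curvature of K\"ahler metrics survives the blow-up of a point. Miao--Yang \cite{MY} extended this to blow-ups along submanifolds; see also \cite{SW1}. They proposed to construct positively curved metrics on a uniruled manifold by starting from a Mori fiber space and passing through bimeromorphic transformations. Theorem \ref{main2} shows that no such program can work for holomorphic sectional curvature.

Sha--Wang \cite{SW2} found uniruled projective manifolds with no K\"ahler metric of nonnegative scalar curvature, hence none with $H\geq0$. That obstruction concerns the K\"ahler cone of one particular model. It cannot apply to all models, since every uniruled projective manifold has a model with a K\"ahler class of positive total scalar curvature; see \cite{CRS}.

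The restrictions coming from $H\ge 0$ in the structure theorems \cite{Mat,ZZ} are vacuous for rationally connected manifolds. Some weaker positivity conditions also behave differently from $H>0$. Mean curvature positivity of the tangent bundle is equivalent to rational connectedness \cite{LZZ}, and uniform RC-positivity is preserved by blow-ups \cite{QSZ}. To our knowledge, Theorem \ref{main} is the first obstruction to $H>0$ which applies to an entire rationally connected birational class.

\subsection{Further discussions}

Consider the following properties of a projective manifold:
\[
\text{rational}\ \Longrightarrow\ \text{birational to a K\"ahler manifold with }H>0\ \Longrightarrow\ \text{rationally connected}.
\]
By Theorem \ref{main}, the second implication is strict. In particular, the proof shows by a curvature argument that $Y_N$ is not rational for large $N$. We do not know whether $Y_N$ is unirational. The dimensions in Theorem \ref{main} come from the search for a convenient fiber, and we do not expect them to be optimal.

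\begin{question}
Is there a rationally connected threefold, for instance a conic bundle with a discriminant of large degree, which is not birational to a K\"ahler manifold with $H>0$?
\end{question}

Our method does not decide whether every Fano manifold has a K\"ahler metric with $H>0$, nor whether $H>0$ is preserved by blow-ups with smooth centers.

The paper is organized as follows. Section \ref{sec2} establishes the properties of $F$ and $Y_N$ that we need. In Section \ref{sec3} we study a K\"ahler metric on an arbitrary model, and in Section \ref{sec4} we derive differential inequalities on the base. Section \ref{sec5} contains the estimates near a double fiber. The main theorems are proved in Section \ref{sec6}, and Section \ref{sec7} contains two remarks. Appendix \ref{app} justifies the integrations by parts.

\section{The examples and their singularities}\label{sec2}

\subsection{Notations}

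\begin{enumerate}[label=(\Roman*)]
\item We write $n=k+l$, $m=n-1=\dim F$, and $\beta=6/5$.

\item For a K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ we put $dV=\omega^n/n!$ and $\Delta=\tr_\omega\ddb$. For real $1$-forms,
\[
\langle\xi,\xi'\rangle=\operatorname{Re}\,g^{i\bar j}\xi_i\xi'_{\bar j},\qquad
\dv\xi=\operatorname{Re}\,g^{i\bar j}\nabla_i\xi_{\bar j}.
\]
We write $\nabla\phi$ for $d\phi$. Thus $\Delta=\dv\nabla$.

\item On the $w$-plane, $dA=\sqrt{-1}\,dw\wedge d\bar w$, and $\avg_A$ is the average over $A$ with respect to $dA$. Riesz measures and Lelong numbers are normalized so that $\log|w|^2$ has mass one and Lelong number one at the origin.

\item The positive constants $C,c,C_1,c_0,\dots$ depend only on $F$ unless otherwise stated. In particular they are independent of $N$, of the model, and of the metric. When we only say that a function is \emph{bounded}, the bound may depend on all these data.
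\end{enumerate}

\subsection{Singularities and divisor classes}

Let $\widehat F\subset\C^{k+l+1}$ be the affine cone over $F$. It is smooth away from the origin, and $F$ is the quotient of $\widehat F\setminus\{0\}$ by the action $t\cdot(x,y,z)=(t^5x,t^6y,t^dz)$.

\begin{lemma}\label{discrep}
The variety $Y_N$ has quotient singularities, and $F\times\Gamma_N\to Y_N$ is \'etale in codimension one. Every exceptional divisor over $Y_N$ has discrepancy at least $1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{discrep}]
The variety $Y_N$ is the quotient of $(\widehat F\setminus\{0\})\times\Gamma_N$ by $\C^*\times\Z/2$. Let $(t,\epsilon)$ be a nontrivial element fixing a point. Since $(x,y)\neq0$ at that point, $t^6=1$ or $t^{10}=1$. Hence $t^{2d}=1$, and the equation of $\widehat F$ is invariant. The element therefore acts trivially on the normal line of $\widehat F$ and on the tangent line of the orbit.

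Recall that the age of a linear map with eigenvalues $e^{2\pi\sqrt{-1}\,r_j}$, $0\le r_j<1$, is $\sum r_j$. By the above, the age on a slice can be computed on the coordinates $x,y,z$ and the tangent line of $\Gamma_N$. There are three cases.
\begin{enumerate}[label=(\arabic*)]
\item If $t^6\ne1$, then $t^6$ is a nontrivial fifth root of unity acting on all $y_j$. The age is at least $l/5>2$.
\item If $t^6=1$ and $t\neq1$, then $t^5$ is a nontrivial sixth root of unity acting on $x_4,\dots,x_k$. The age is at least $(k-3)/6>2$.
\item If $t=1$, the eigenvalue $-1$ occurs four times, and the age is $2$.
\end{enumerate}
So $Y_N$ is locally $\C^n/\mathsf G$, where $\mathsf G$ is finite and all its nontrivial elements have age at least $2$. In particular the action of $\C^*\times\Z/2$ is free in codimension one.

We finish with the Reid--Tai argument \cite{Reid}. Let $E$ be an exceptional divisor over $\C^n/\mathsf G$, and $E'$ a divisor over $\C^n$ lying above it, with inertia group of order $e$. The discrepancies satisfy $a(E)+1=(a(E')+1)/e$. If $e=1$, then $a(E)=a(E')\ge1$. If $e>1$, take the generator of the inertia group which multiplies a uniformizer by $e^{2\pi\sqrt{-1}/e}$, and coordinates $z_j$ which diagonalize it. Then $\ord_{E'}z_j\equiv er_j \pmod e$. Hence
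\[
a(E')+1\ge\sum_j\ord_{E'}z_j\ge e\sum_j r_j\ge 2e. \qedhere
\]
\end{proof}

\begin{lemma}\label{classes}
The variety $F$ is Fano, and its class group is generated by $-K_F=\mathcal O(1)$. The variety $Y_N$ is rationally connected and has Picard number two.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{classes}]
The nowhere vanishing form $dx\wedge dy/z$ on $\widehat F\setminus\{0\}$ has weight $5k+6l-d=1$. As $\C^*$ acts freely in codimension one, $-K_F=\mathcal O(1)$. The cone $\widehat F$ is an isolated hypersurface singularity of dimension at least $4$, so it is factorial \cite[Expos\'e XI]{SGA2}. Thus $\mathcal O(1)$ generates the class group.

A Fano variety with quotient singularities is rationally connected \cite{QZhang}. The general fiber of $Y_N\to\PP^1$ is $F$, so $Y_N$ is rationally connected by \cite{GHS}. Finally, $F$ has irregularity zero, so divisors on $F\times\Gamma_N$ are numerically combinations of $-K_F$ and a fiber.
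\end{proof}

\subsection{Exponential integrability on the fiber}

Put $\|(x,y)\|^2=(\sum|x_i|^{12}+\sum|y_j|^{10})^{1/30}$. It defines a Hermitian metric on $-K_F$, with curvature form $\omega_F=\ddb\log\|(x,y)\|^2$. This form is a multiple of the pull-back of the Fubini--Study form by the finite map $[x_i^6:y_j^5]$. So $\omega_F\ge0$, and $\omega_F^m>0$ almost everywhere.

Let $\Omega$ be the probability measure on $F$ determined by this metric. It is a smooth volume form in the orbifold sense, and $\Ric(\Omega)=\omega_F$. Both $\omega_F$ and $\Omega$ are invariant under $\iota$.

\begin{lemma}\label{alpha}
Every $\omega_F$-plurisubharmonic function $\varphi$ with $\int_F\varphi\,\Omega=0$ satisfies
\[
\varphi\le C,\qquad \int_Fe^{-2\beta\varphi}\,\Omega\le C.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{alpha}]
These functions form a compact family in $L^1$, and they are uniformly bounded above \cite[Chapter 8]{GZ}. The function $U=\log\|(x,y)\|^2+\varphi$ is plurisubharmonic on $\widehat F\setminus\{0\}$. Its trace
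\[
U'(x,y)=U(x,y,z)+U(x,y,-z)
\]
is plurisubharmonic on $\C^{k+l}$, and $U'(t^5x,t^6y)=U'(x,y)+2\log|t|^2$. Hence $U'-\frac25\log(1+|x|^2+|y|^2)$ is bounded above. All Lelong numbers of $U'$ are therefore at most $2/5$.

The Lelong number of $U$ at a point is at most that of $U'$ at its image. This is clear at an unramified point. At a ramified point the squared distance upstairs is bounded by a multiple of the distance downstairs, and both terms of $U'$ contribute. So all Lelong numbers of $U$ are at most $2/5$.

We now use Zeriahi's uniform version of Skoda's theorem \cite{Zer}. It states that if a compact family of plurisubharmonic functions has Lelong numbers at most $\gamma$ on a compact set, and $\alpha\gamma<1$, then the integrals of $e^{-\alpha U}$ over that set are uniformly bounded. Apply it to the set $\{1\le\|(x,y)\|\le2\}\subset\widehat F$, with $\alpha=2\beta<5/2$.
\end{proof}

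\subsection{A metric on the base}

Let $w_1,\dots,w_N$ be the $N$-th roots of unity. The sphere carries a hyperbolic metric with cone angle $2\pi/5$ at $0$ and $\infty$ and cone angle $\pi$ at $1$. Let $\eta\,dA$ be its pull-back by $w\mapsto w^N$, normalized so that
\begin{equation}\label{eta1}
(\log\eta)_{\ww}=\eta\qquad\text{on }\C^*\setminus\{w_1,\dots,w_N\}.
\end{equation}
Since $N\ge5$, the pull-back of $\eta\,dA$ to $\Gamma_N$ is bounded by a smooth area form. On the disc $|w-w_i|\le1/N$, the function $w^N$ stays in a fixed compact subset of $\C^*$, and its derivative is comparable to $N$. Hence
\begin{equation}\label{eta2}
\eta\ge\frac{cN}{|w-w_i|}\ge cN^2\qquad\text{for }|w-w_i|\le1/N.
\end{equation}

\section{A K\"ahler metric on a birational model}\label{sec3}

From here to the end of Section \ref{sec5}, $(X,\omega)$ is a compact K\"ahler manifold with $H\ge0$ which is bimeromorphic to $Y_N$. Then $X$ is projective and rationally connected. Its scalar curvature $S(\omega)$ is nonnegative, since it is a positive multiple of the average of $H$ at each point.

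\subsection{The potential and two auxiliary functions}

Choose a smooth projective $W$ with birational morphisms $\pi:W\to X$ and $\sigma:W\to Y_N$. We may assume that the fractional ideal generated by the coefficients of the meromorphic form $dw$ on $X$ becomes invertible on $W$. We may also assume that its support and the exceptional loci of $\pi$ and $\sigma$ lie in a simple normal crossing divisor $D$.

Let $f:W\to\PP^1$ be the map given by $w$. Choose a finite set $\Sigma$, containing $0,\infty,w_1,\dots,w_N$, such that $f$ and its restrictions to the strata of $D$ are submersions over $\U=\PP^1\setminus\Sigma$. We regard
\[
X^\circ=f^{-1}(\U)\setminus D
\]
as a Zariski open subset of both $X$ and $Y_N$. Its fiber $X_w$ is identified, up to $\iota$, with a Zariski open subset of $F$.

Since $h^{2,0}(W)=0$, Lemma \ref{classes} shows that $H^{1,1}(W,\R)$ is spanned by $[\omega_F]$, $[f^*\omega_{FS}]$ and the $\sigma$-exceptional divisors. By the $\partial\bar\partial$-lemma,
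\[
\omega=b\,\omega_F+b'f^*\omega_{FS}+\ddb\varphi'\qquad\text{on }X^\circ,
\]
where $\varphi'$ is the sum of a smooth function on $W$ and of multiples of $\log|s_E|^2$, with $E$ exceptional for $\sigma$. The function $\varphi'$ is quasi-plurisubharmonic on $F\times\Gamma_N$ outside a set of codimension two, and so it extends across that set. Restricting to a general fiber, we see that $b>0$. \textbf{We rescale $\omega$ so that $b=1$.}

Put $\varphi=\varphi'+b'\log(1+|w|^2)$, so that $\omega=\omega_F+\ddb\varphi$. The function
\[
\Phi(w)=\int_F\varphi(\cdot,w)\,\Omega
\]
is subharmonic on $\C$. We define two measures on $X_w$ and two functions on $X^\circ$ by
\[
\mu_w=\frac{\omega^m}{m!}\Big|_{X_w},\qquad
\nu_w=e^{-\beta(\varphi-\Phi)}\Omega,\qquad
u=\log|dw|^2_\omega,\qquad
G=\log\frac{\nu_w\wedge dA}{dV}.
\]
They are related by
\begin{equation}\label{measures}
e^u\,dV=\mu_w\wedge dA,\qquad \nu_w=e^{G-u}\mu_w .
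\end{equation}
The total mass $v$ of $\mu_w$ is independent of $w\in\U$. It is at most $\int_F\omega_F^m/m!$, because $\omega|_{X_w}$ is the restriction of a closed positive current in the class of $\omega_F$. Together with Lemma \ref{alpha}, this gives
\begin{equation}\label{basic}
v\le C,\qquad \nu_w\ge c\,\Omega,\qquad \nu_w(F)\le C,\qquad
\int_Fe^{-2\beta(\varphi-\Phi)}\Omega\le C .
\end{equation}
Along the curves $\{\mathrm{pt}\}\times\Gamma_N$ we have $\varphi_{\ww}=|\partial_w|^2_\omega\ge e^{-u}$. Averaging over $F$, we obtain
\begin{equation}\label{Phi}
\Phi_{\ww}\ge\int_Fe^{-u}\,\Omega .
\end{equation}
One may think of $\Phi_{\ww}\,dA$ as the area form of the base.

The functions $\Phi$, $Q$, $\ell_s[g]$ and $\Lambda_s[g]$ that we consider on the base are smooth on $\U$; see Appendix \ref{app}.

\subsection{Bochner formulas}

Write $\nabla\phi=\nh\phi+\nv\phi$, where $\nh\phi$ is the orthogonal projection to the span of $dw$ and $d\bar w$. The \emph{horizontal Laplacian} is $\Lh\phi=\dv\nh\phi$. For a function of $w$ alone,
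\[
\Lh\chi=\Delta\chi=\chi_{\ww}\,e^u.
\]

\begin{lemma}\label{bochner}
On $X^\circ$ we have
\begin{align}
\Lh u&\ge 2|\nv u|^2,\label{Bu}\\
\Delta G&\ge(\beta-1)\tr_\omega\omega_F+\beta\,\Phi_{\ww}\,e^u-\beta n.\label{BG}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bochner}]
In this proof, subscripts denote covariant derivatives. Choose normal coordinates at a point so that $w_\alpha=0$ there for $\alpha\ge2$. We have $w_{ij}=w_{ji}$ and $w_{i\bar j}=0$. Therefore $u_j=w_{1j}/w_1$, and
\[
u_{1\bar1}=R_{1\bar11\bar1}+\sum_{\alpha\ge2}\frac{|w_{\alpha1}|^2}{|w_1|^2}=R_{1\bar11\bar1}+|\nv u|^2 .
\]
For a real function $\phi$ we have $(\nh\phi)_{\bar i}=e^{-u}\,\overline{w_i}\sum_jw_j\phi_{\bar j}$. Taking the divergence gives
\[
\Lh\phi=\phi_{1\bar1}+\operatorname{Re}\Big(\sum_ju_j\phi_{\bar j}-u_1\phi_{\bar1}\Big)=\phi_{1\bar1}+\langle\nv u,\nv\phi\rangle .
\]
Hence $\Lh u=R_{1\bar11\bar1}+2|\nv u|^2$, and \eqref{Bu} follows from $H\geq0$. By the definition of $G$,
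\begin{equation}\label{ddG}
\ddb G=\Ric(\omega)+(\beta-1)\omega_F-\beta\omega+\beta\,\Phi_{\ww}\,dA .
\end{equation}
Its trace gives \eqref{BG}, since $S(\omega)\ge0$.
\end{proof}

\subsection{Behavior at the boundary}

The next lemma is the only place where the multiplicity of the special fibers enters. It does so through the poles of $\eta$.

\begin{lemma}\label{bounded}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The function $G+\log\eta$ is bounded above on $X^\circ$.
\item Let $\tilde u=u-2\log(1+|w|^2)$. Then $\int_{X_w}\max(\tilde u,0)\,d\mu_w$ is bounded on $\U$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bounded}]
(1) Put $\widetilde G=G+\log\eta$ and $\Theta=\Omega\wedge\eta\,dA$, so that
\[
e^{\widetilde G}=e^{-\beta(\varphi-\Phi)}\,\Theta/dV .
\]
By \eqref{eta1} and \eqref{ddG}, $\ddb\widetilde G\ge\Ric(\omega)-\beta\omega$ on $X^\circ$, and the right-hand side is smooth on $X$. Quasi-plurisubharmonic functions extend across analytic sets of codimension two. It is therefore enough to bound $\widetilde G$ above near a general point of each prime divisor $E\subset X\setminus X^\circ$. Write $E=\{z_1=0\}$ there.

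If $E$ is also a divisor on $Y_N$, then $\Theta/dV$ and $\varphi'$ are bounded near this point. Also $\Phi-\varphi=\int_F\varphi'\Omega-\varphi'$, and $\varphi'$ is bounded above on $F\times\Gamma_N$. So $\widetilde G$ is bounded above.

If $E$ is exceptional over $Y_N$, then $\Theta/(|z_1|^2dV)$ is bounded by Lemma \ref{discrep}. By \eqref{basic},
\[
\int e^{2\widetilde G}\,\frac{dV}{\Theta}\,dV=\int e^{-2\beta(\varphi-\Phi)}\,\Theta<\infty .
\]
Thus $e^{2\widetilde G}|z_1|^{-2}$ is integrable near the point. Apply the sub-mean value inequality to $e^{2\widetilde G}$ on polydiscs of radius $|z_1|/2$ in the first variable and of fixed radius in the others. It shows that $\widetilde G$ is bounded above.

(2) The function $e^{\tilde u}$ is a constant multiple of $f^*\omega_{FS}\wedge\omega^m/\omega^n$. So $\tilde u\le-\varrho$, where $\varrho=\log|s_{K_{W/X}}|^2\le0$ for a suitable smooth metric on $K_{W/X}$, with curvature form $\vartheta$. The form $\pi^*\omega^m$ restricts to zero on each $\pi$-exceptional divisor. By the Poincar\'e--Lelong formula,
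\[
\ddb f_*(\varrho\,\pi^*\omega^m)=-f_*(\vartheta\wedge\pi^*\omega^m)\qquad\text{on }\PP^1 .
\]
The right-hand side has an $L^p$ density for some $p>1$. Indeed, fix a K\"ahler metric on $W$, and let $p'$ be the conjugate exponent. H\"older's inequality gives
\[
\int_W|\chi\circ f|\le\Big(\int_W|\chi\circ f|^{p'}|df|^2\Big)^{1/p'}\Big(\int_W|df|^{-2(p-1)}\Big)^{1/p}.
\]
The first factor is a multiple of $\|\chi\|_{L^{p'}}$, and the second is finite for $p$ close to $1$. It follows that $f_*(\varrho\,\pi^*\omega^m)$ is continuous on $\PP^1$.
\end{proof}

We integrate along the fibers by means of the following lemma, proved in Appendix \ref{app}. In it, integrability and bounds are required only over compact subsets of $\U$.

\begin{lemma}\label{parts}
Let $\Xi\in L^2(e^udV)$ be a smooth function on $X^\circ$. Let $\xi\in L^2(dV)$ be a smooth real $1$-form with horizontal part $\nh\Xi$. Suppose that $\dv\xi\ge h$, where $h/(1+e^u)$ is bounded below. Then, in the sense of distributions on $\U$,
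\[
\Big(\int_{X_w}\Xi\,d\mu_w\Big)_{\ww}\ge\int_{X_w}h\,e^{-u}\,d\mu_w .
\]
Moreover, $e^{-u}$ and $e^G$ are bounded, $u\in L^2(e^udV)$, and both $\nabla u$ and $e^G\nabla G$ belong to $L^2(dV)$.
\end{lemma}

\section{Differential inequalities on the base}\label{sec4}

\subsection{Consequences of nonnegative scalar curvature}

Put
\[
Q(w)=\int_{X_w}e^G\,d\mu_w=\int_{X_w}e^u\,d\nu_w,\qquad
T(w)=\int_{X_w}\tr_\omega\omega_F\,d\nu_w .
\]
An upper bound for $Q$ says that the base is not too small. An upper bound for $T$ says that the fiber metric is not too degenerate. Fix $C_1$ such that $\beta n\,\nu_w(F)\le C_1$, as allowed by \eqref{basic}.

\begin{proposition}\label{propQ}
We have $Q\le C_1/\eta$ on $\U$, and almost everywhere
\begin{equation}\label{logQ}
(\log Q)_{\ww}\ge\beta\,\Phi_{\ww}+\frac{(\beta-1)T-C_1}{Q}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propQ}]
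Apply Lemma \ref{parts} to $\Xi=e^G/Q$ and $\xi=\nabla\Xi$. The fiber integral of $\Xi$ is constant, and $\dv\xi\ge\Xi\,\Delta(G-\log Q)$. So \eqref{measures} and \eqref{BG} give \eqref{logQ}.

By \eqref{eta1} and \eqref{logQ}, $(\log\eta Q)_{\ww}\ge\eta-C_1/Q$. Thus $\log\eta Q$ is strictly subharmonic wherever $\eta Q>C_1$. It is bounded above by Lemma \ref{bounded}. Hence $\max(\log\eta Q,\log C_1)$ extends to a subharmonic function on $\PP^1$. It must be constant, and the constant is $\log C_1$.
\end{proof}

\subsection{A star function}

Let $\Psi(x)=\log(1+e^x)$. We use that
\begin{equation}\label{Psi}
0<\Psi''\le\Psi'\le\min(1,e^x).
\end{equation}
For $0<s<v$ and a function $g$ which is integrable on the fibers, define
\[
\Lambda_s[g](w)=\min_{\ell\in\R}\Big\{s\ell+\int_{X_w}\Psi(g-\ell)\,d\mu_w\Big\}.
\]
This is a smoothed version of the largest integral of $g$ over a set of measure $s$. The minimum is attained at the unique number $\ell_s[g](w)$ with
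\begin{equation}\label{level}
\int_{X_w}\Psi'(g-\ell_s[g])\,d\mu_w=s .
\end{equation}
The level $\ell_s[g]$ increases with $g$ and decreases with $s$. We abbreviate $\Lambda_s=\Lambda_s[u]$ and $\ell_s=\ell_s[u]$.

Using $\ell_s$ and $\ell_{s'}$ as competitors for each other, we get
\begin{equation}\label{slopes}
\ell_{s'}\le\frac{\Lambda_{s'}-\Lambda_s}{s'-s}\le\ell_s\qquad\text{for }s<s'.
\end{equation}
If $g\ge u$, then the convexity of $\Psi$, \eqref{level} and $\Psi'\le1$ give
\begin{equation}\label{sandwich}
\int_{X_w}\Psi'(u-\ell_s)(g-u)\,d\mu_w\le\Lambda_s[g]-\Lambda_s\le\int_{X_w}(g-u)\,d\mu_w .
\end{equation}

\begin{proposition}\label{propL}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The function $\Lambda_s$ extends to a subharmonic function on $\C$ with logarithmic growth. Its Riesz measure $\mathfrak m_s$ has total mass at most $2s$.
\item Let $\lambda\ge0$, $1\le i\le N$, and $g=\log\big(e^u+\lambda|w-w_i|^{-1}e^G\big)$. Then $\Lambda_s[g]$ is bounded above near each point of $\C^*$, and
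\begin{equation}\label{Lg}
(\Lambda_s[g])_{\ww}\ge-\frac{C_1\lambda}{|w-w_i|}\,e^{-\ell_s}\qquad\text{on }\U .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propL}]
We first prove \eqref{Lg}. Put $\ell=\ell_s[g]$ and $p=\lambda|w-w_i|^{-1}e^{G-g}\in[0,1)$. Write $\Psi'$ and $\Psi''$ for the values at $g-\ell$. We apply Lemma \ref{parts} to
\[
\Xi=\Psi(g-\ell),\qquad \xi=\nh\Xi+\Psi'p\,\nv G .
\]
The integrability assumptions hold because $p\,e^{-G}$ is bounded over compact subsets of $\U$.

The function $\log(e^x+e^y)$ is convex, and $\log|w-w_i|$ is harmonic on $\U$. Hence $\Lh g\ge(1-p)\Lh u+p\,\Lh G$, and
\[
\dv\xi\ge\Psi'(1-p)\Lh u+\Psi'p\,\Delta G-\Psi'\ell_{\ww}\,e^u+\langle\nv(\Psi'p),\nv G\rangle .
\]
A direct calculation gives
\[
\nv(\Psi'p)=\big(\Psi''p^2+\Psi'p(1-p)\big)\nv G+(\Psi''-\Psi')\,p(1-p)\,\nv u .
\]
By \eqref{Psi},
\[
\langle\nv(\Psi'p),\nv G\rangle\ge\Psi'p(1-p)\big(|\nv G|^2-|\nv G||\nv u|\big)\ge-\tfrac14\Psi'(1-p)|\nv u|^2 .
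\]
This term is absorbed by \eqref{Bu}. Since $\Delta G\ge-\beta n$, we conclude that
\[
\dv\xi\ge-\beta n\,\Psi'p-\Psi'\ell_{\ww}\,e^u .
\]
Now Lemma \ref{parts} and \eqref{level} yield
\[
\Big(s\ell+\int_{X_w}\Xi\,d\mu_w\Big)_{\ww}\ge-\beta n\int_{X_w}\Psi'p\,e^{-u}\,d\mu_w .
\]
Finally, $\Psi'p\,e^{-u}\le\lambda|w-w_i|^{-1}e^{-\ell}e^{G-u}$ by \eqref{Psi}, and $\ell\ge\ell_s$. With \eqref{measures}, this proves \eqref{Lg}.

By \eqref{eta2} and Lemma \ref{bounded}(1), $|w-w_i|^{-1}e^G$ is bounded over compact subsets of $\C^*$. As $\Lambda_s[g]\le\int\Psi(g)\,d\mu_w$, Lemma \ref{bounded}(2) gives the upper bound in (2).

For (1), take $\lambda=0$. Then $\Lambda_s$ is subharmonic on $\U$. By Lemma \ref{bounded}(2),
\[
\Lambda_s-2s\log(1+|w|^2)=\Lambda_s[\tilde u]
\]
is bounded above. This gives both the extension and the bound on the mass.
\end{proof}

\section{Estimates near a double fiber}\label{sec5}

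Fix $i$, and write
\[
D_r=\{|w-w_i|<r\},\qquad A_r=\{r/2<|w-w_i|<r\},\qquad r\le1/2 .
\]
If we use $(w-w_i)/r$ as the coordinate on the base, then $u$ and $G$ decrease by $\log r^2$. The function $Q$ is divided by $r^2$, and $\Phi_{\ww}$ is multiplied by $r^2$. The quantities $T$, $\mu_w$, $\nu_w$ and $\mathfrak m_s$ do not change. The inequalities \eqref{Phi}, \eqref{logQ} and \eqref{Lg} keep their form.

\begin{definition}
Let $\delta,\epsilon>0$. The point $w_i$ is \emph{$(\delta,\epsilon)$-good at scale $r$} if
\[
\sum_{0<j\delta<v}\int_\C\min\Big(1,\frac r{|w-w_i|}\Big)\,d\mathfrak m_{j\delta}(w)\le\epsilon .
\]
\end{definition}

A point which is good at one scale is good at every smaller scale.

\subsection{A lower bound for the area}

In the next proposition it is essential that $\kappa$ and $c_0$ do not depend on $K$.

\begin{proposition}\label{proparea}
There exist $\kappa\in(0,1/2)$ and $c_0>0$ with the following property. For every $K>0$ there exist $\delta,\epsilon>0$, depending only on $F$ and $K$, such that if $\rho/\kappa\le1/2$, if $w_i$ is $(\delta,\epsilon)$-good at scale $\rho/\kappa$, and if
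\[
\int_{A_\rho}T\,dA\le K\rho^2,
\]
then
\begin{equation}\label{area}
\Phi_{\ww}\ge c_0\,\rho^{-2}\quad\text{on at least half of the area of }A_\rho .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{proparea}]
Change the coordinate so that $w_i=0$ and $\rho=\kappa$. Then $w_i$ is good at scale $1$, and $\avg_{A_\kappa}T\le CK$. We use one more parameter $\lambda>0$. The parameters will be chosen in the order $\kappa,\lambda,\delta,\epsilon$, and the constants $C$ below depend on none of them. In Steps 1 and 2 we assume that $v>2\delta$.

\medskip
\textbf{Step 1.} Choice of a level.
\medskip

Put $s_j=j\delta$, and let $J\geq1$ be defined by $s_{J+1}<v\le s_{J+2}$. For $s=s_j$ with $1\le j\le J+1$, the Riesz representation gives, on $D_1$,
\[
\Lambda_s(w)=\mathrm{const}+\int_{|\tau|<2}\log|w-\tau|^2\,d\mathfrak m_s(\tau)+\int_{|\tau|\ge2}\log\Big|1-\frac w\tau\Big|^2d\mathfrak m_s(\tau).
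\]
Let $R_s$ be the sum of the two integrals. The measure $\min(1,|\tau|^{-1})\,\mathfrak m_s$ has mass at most $\epsilon$. So Jensen's inequality gives $\int_{D_1}e^{|R_s|/(C\epsilon)}\,dA\le C$.

For $1\le j\le J$ put $\theta_j=(\Lambda_{s_{j+1}}-\Lambda_{s_j})/\delta$. If $\epsilon/\delta$ is small, as we shall assume, there are constants $\bar\theta_j$ such that
\begin{equation}\label{osc}
\int_{D_1}e^{8|\theta_j-\bar\theta_j|}\,dA\le C,\qquad
\int_{D_1}|\theta_j-\bar\theta_j|\,dA\le\frac{C\epsilon}\delta .
\end{equation}
From now on, $j$ is the largest index with $\bar\theta_j\ge0$. We put $j=0$ if there is none.

Let $\mathcal E=\{w\in D_1:\theta_{j+1}(w)>1\}$ if $j<J$, and $\mathcal E=\emptyset$ if $j=J$. By \eqref{osc}, the area of $\mathcal E$ is at most $C\epsilon/\delta$.

\medskip
\textbf{Step 2.} Comparison of two star functions.
\medskip

Suppose that $j\ge1$, and put $s=s_j$. Consider
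\[
g=\log\big(e^u+\lambda|w|^{-1}e^G\big),\qquad \mathcal D=\Lambda_s[g]-\Lambda_s .
\]
Since $g-u\le\lambda|w|^{-1}e^{G-u}$, the estimates \eqref{measures}, \eqref{basic} and \eqref{sandwich} give
\begin{equation}\label{D0}
0\le\mathcal D\le C\lambda/|w| .
\end{equation}
We improve this near the origin.

By \eqref{slopes} and the choice of $j$, we have $\ell_s\ge\theta_j\ge-|\theta_j-\bar\theta_j|$. So \eqref{osc} and H\"older's inequality show that $|w|^{-1}e^{-\ell_s}$ has norm at most $C$ in $L^{3/2}(D_1)$. Hence there is a function $P$ on $D_1$ with
\[
P_{\ww}=C_1|w|^{-1}e^{-\ell_s},\qquad |P|\le C .
\]
By Proposition \ref{propL}(2), $\Lambda_s[g]+\lambda P$ extends to a subharmonic function on all of $D_1$.

Let $\mathcal H$ be the least harmonic majorant of $\Lambda_s$ on $D_1$. By \eqref{D0}, the upper limits of $\Lambda_s[g]+\lambda P-\mathcal H$ at $\partial D_1$ are at most $C\lambda$. The maximum principle gives
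\[
\mathcal D\le C\lambda+(\mathcal H-\Lambda_s)\qquad\text{on }D_1\cap\U .
\]
The last term is the Green potential of a measure of mass at most $\epsilon$. Therefore
\begin{equation}\label{D1}
\avg_{A_\kappa}\mathcal D\le C\lambda+C\epsilon\kappa^{-2}.
\end{equation}
If $j=0$, we put $\mathcal D=0$.

\medskip
\textbf{Step 3.} The set where $u\ge1$ and the fiber is not degenerate.
\medskip

Let $h=\min(1,\lambda\kappa^{-1}e^{G-u})$. We claim that
\begin{equation}\label{fast}
\int_{X_w\cap\{u\ge1\}}h\,d\mu_w\le3\,\mathcal D(w)+4\delta\qquad\text{for }w\in(A_\kappa\cap\U)\setminus\mathcal E .
\end{equation}
If $v\le2\delta$, this holds trivially with $\mathcal D=0$ and $\mathcal E=\emptyset$.

Otherwise, put $q_0=0$, $q_{J+2}=1$, and $q_a=\Psi'(u-\ell_{s_a})$ for $1\le a\le J+1$. Then $q_j\le q_{j+2}$, and $\int(q_{j+2}-q_j)\,d\mu_w\le2\delta$ by \eqref{level}. If $j<J$, then \eqref{slopes} gives $\ell_{s_{j+2}}\le\theta_{j+1}\le1$ outside $\mathcal E$. So in all cases $q_{j+2}\ge1/2$ on $\{u\ge1\}$, and
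\[
\int_{\{u\ge1\}}h\,d\mu_w\le2\int q_{j+2}\,h\,d\mu_w\le2\int q_j\,h\,d\mu_w+4\delta .
\]
This proves \eqref{fast} if $j=0$. If $j\ge1$, then $g-u\ge h\log2$ over $A_\kappa$, and \eqref{fast} follows from \eqref{sandwich}.

Now let
\[
\mathcal B_w=X_w\cap\{u\ge1\}\cap\{e^{G-u}\le\kappa/\lambda\}.
\]
On this set $h\,\mu_w=\lambda\kappa^{-1}\nu_w\ge c\lambda\kappa^{-1}\Omega$. Combining \eqref{D1}, \eqref{fast} and the bound for the area of $\mathcal E$, we obtain
\begin{equation}\label{Bw}
\avg_{A_\kappa}\Omega(\mathcal B_w)\le C_3\kappa+C_3\Big(\frac{\epsilon}{\lambda\kappa}+\frac{\kappa\delta}{\lambda}+\frac{\epsilon}{\delta\kappa^2}\Big).
\end{equation}

\medskip
\textbf{Step 4.} Choice of the parameters.
\medskip

Fix $\kappa<1/2$ with $C_3\kappa\le1/16$. It depends only on $F$.

By the inequality of arithmetic and geometric means,
\[
e^{G-u}=\frac{\nu_w}{\mu_w}\le e^{-\beta(\varphi-\Phi)}\cdot\frac{m!\,\Omega}{\omega_F^m}\cdot(\tr_\omega\omega_F)^m .
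\]
Consider the product of $\Omega$ and the normalized area measure of $A_\kappa$. With respect to it, the first factor has integral at most $C$, and $\tr_\omega\omega_F$ has integral at most $CK$, by \eqref{basic}. The second factor is a fixed function on $F$ which is finite almost everywhere. By Chebyshev's inequality we can choose $\lambda$, depending only on $F$ and $K$, such that
\[
\avg_{A_\kappa}\Omega\big(X_w\cap\{e^{G-u}>\kappa/\lambda\}\big)\le1/16 .
\]

Next choose $\delta$, and then $\epsilon$, so small that \eqref{osc} holds and the last term of \eqref{Bw} is at most $1/8$. Then
\[
\avg_{A_\kappa}\Omega\big(X_w\cap\{u\ge1\}\big)\le1/4 .
\]
So $\Omega(X_w\cap\{u<1\})\ge1/2$ on at least half of $A_\kappa$. For these $w$, \eqref{Phi} gives $\Phi_{\ww}\ge1/(2e)$. This is \eqref{area} with $c_0=\kappa^2/(2e)$.
\end{proof}

\subsection{Passing to a smaller scale}

\begin{proposition}\label{propdecay}
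There exist an integer $I\ge2$ and a constant $C_2$, depending only on $F$, with the following property. If $r\le 1/2$ and \eqref{area} holds for $\rho=2^{-j}r$, $j=1,\dots,I$, then
\[
\sup_{D_{2^{-I}r}\cap\U}Q\le4^{-I}\Big(\frac12\sup_{D_r\cap\U}Q+C_2r^2\Big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propdecay}]
Change the coordinate so that $w_i=0$ and $r=1$. For $1\le j\le I$, let $\phi=c_04^j$ on the part of $A_{2^{-j}}$ where $\Phi_{\ww}\ge c_04^j$. Let $\phi=0$ elsewhere. Then $0\le\phi\le\Phi_{\ww}$, and $\phi$ has integral at least $c$ over each of these annuli. The Green potential
\[
\Phi_1(w)=\frac1{2\pi}\int_{D_1}\log\Big|\frac{w-\tau}{1-\bar\tau w}\Big|^2\phi(\tau)\,dA(\tau)
\]
satisfies $(\Phi_1)_{\ww}=\phi$ and vanishes on $\partial D_1$.

If $|w|\le2^{-I}$ and $\tau\in A_{2^{-j}}$, then $|w-\tau|/|1-\bar\tau w|\le2^{2-j}$. Hence $\Phi_1\le-c\sum_{j=2}^I(j-2)$ on $D_{2^{-I}}$. This sum grows quadratically in $I$. So we can fix $I$, depending only on $F$, such that
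\[
e^{\beta\Phi_1}\le\tfrac12\,4^{-I}\qquad\text{on }D_{2^{-I}} .
\]
With $I$ fixed, we have $\Phi_1\ge-C$ on $D_1$.

Put $Q_1=Qe^{-\beta\Phi_1}$. By \eqref{logQ}, $(\log Q_1)_{\ww}\ge-C_1/Q$, and therefore
\[
(Q_1)_{\ww}\ge-C_1e^{-\beta\Phi_1}\ge-C .
\]
The function $Q_1$ is bounded by Proposition \ref{propQ}, so $Q_1+C|w|^2$ extends to a subharmonic function on $D_1$. The maximum principle gives $Q_1\le\sup_{D_1\cap\U}Q+C$. Multiplying by $e^{\beta\Phi_1}$ completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main2}]
Rational connectedness was proved in Lemma \ref{classes}. Suppose that $X$ is bimeromorphic to $Y_N$ and carries a K\"ahler metric $\omega$ with $H\ge0$. We use the notation of Sections \ref{sec3}--\ref{sec5}.

\medskip
\textbf{Step 1.} Choice of the constants.
\medskip

For $r\le 1/N$, consider the condition
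\begin{equation}\label{induct}
Q\le K_0\,r^2\qquad\text{on }D_r\cap\U .
\end{equation}
By Proposition \ref{propQ} and \eqref{eta2}, we can fix $K_0\ge2C_2$, depending only on $F$, such that \eqref{induct} holds for $r=1/N$ and every $i$.

By \eqref{logQ}, $Q_{\ww}\ge(\beta-1)T-C_1$. So if \eqref{induct} holds, then $Q+C_1|w-w_i|^2$ extends to a nonnegative subharmonic function on $D_r$. It is at most $(K_0+C_1)r^2$, and its Laplacian dominates $(\beta-1)T$. Testing against a cut-off function gives
\[
\int_{D_{r/2}}T\,dA\le C(K_0+C_1)\,r^2 .
\]
Hence there is $K$, depending only on $F$, such that \eqref{induct} implies
\begin{equation}\label{Tbound}
\int_{A_\rho}T\,dA\le K\rho^2\qquad\text{for }\rho=2^{-j}r,\quad 1\le j\le I .
\end{equation}
Let $\delta$ and $\epsilon$ be given by Proposition \ref{proparea} for this $K$. They depend only on $F$.

\medskip
\textbf{Step 2.} Choice of the fiber.
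\medskip

By Proposition \ref{propL}(1) and \eqref{basic}, the measure $\sum_{0<j\delta<v}\mathfrak m_{j\delta}$ has total mass at most $C/\delta$. Put $R=1/(\kappa N)$. The roots of unity are spaced at distance comparable to $1/N$, so
\[
\frac1N\sum_{i=1}^N\min\Big(1,\frac R{|w-w_i|}\Big)\le\frac{C\log N}{\kappa N}\qquad\text{for all }w\in\C .
\]
Choose $N_0$ such that $R\le1/2$ and $C^2\log N/(\kappa\delta N)\le\epsilon$ for $N\ge N_0$. For such $N$, some $w_i$ is $(\delta,\epsilon)$-good at scale $R$. We fix this $i$.

\medskip
\textbf{Step 3.} The iteration.
\medskip

Suppose that \eqref{induct} holds for some $r\le1/N$. By \eqref{Tbound} and Proposition \ref{proparea}, \eqref{area} holds for $\rho=2^{-j}r$, $1\le j\le I$. Then Proposition \ref{propdecay} gives
\[
Q\le4^{-I}\Big(\frac{K_0}2+C_2\Big)r^2\le K_0\,(2^{-I}r)^2\qquad\text{on }D_{2^{-I}r}\cap\U .
\]
This is \eqref{induct} with $2^{-I}r$ in place of $r$.

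Starting from $r=1/N$, we conclude by induction that \eqref{area} holds for $\rho=2^{-j}/N$ and every $j\ge1$. Thus $\Phi$ has Riesz mass at least $c$ on each of infinitely many disjoint annuli in $D_{1/N}$. This is impossible, since $\Phi$ is subharmonic on $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The admissible values are $k=17+3a$ and $l=11+5b$ with $a,b\ge0$. So $n=28+3a+5b$, which takes the value $28$ and all values at least $36$. Take a projective resolution of $Y_N$, with $N\ge N_0$ even.
\end{proof}

\section{Further remarks}\label{sec7}

\begin{remark}
The equation \eqref{defF} was used only through Lemmas \ref{discrep}--\ref{alpha}. The proof therefore applies to other Fano orbifolds $F$ with an involution. It suffices that $F$ has Picard number one and $\alpha$-invariant larger than $2$, and that the conclusion of Lemma \ref{discrep} holds. One then takes $\beta>1$ with $2\beta$ smaller than the $\alpha$-invariant. An example of smaller dimension would improve Theorem \ref{main} at once.
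\end{remark}

\begin{remark}
The assumption $H\ge0$ entered only in Lemma \ref{bochner}. There we used $S(\omega)\ge0$, and $H\ge0$ in the one direction orthogonal to the fibers. Scalar curvature alone does not see the double fibers. Indeed, $F$ has an invariant orbifold K\"ahler metric with positive Ricci curvature, by the Calabi--Yau theorem. Its product with a large multiple of the hyperbolic metric of $\Gamma_N$ is an orbifold K\"ahler metric on $Y_N$ with positive scalar curvature, for every $N$.
\end{remark}

\appendix

\section{Integration along the fibers}\label{app}

We work over a compact subset of $\U$. Near each point of $W$ there are coordinates $(z_1,\dots,z_m,w)$ in which $D$ is a union of hyperplanes $\{z_\alpha=0\}$. By the choice of $W$, each of $\varphi$, $u$ and $G$ has the form
\begin{equation}\label{logform}
\sum_\alpha c_\alpha\log|z_\alpha|^2+(\text{a smooth function}),
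\end{equation}
with constants $c_\alpha$. For $G$ this uses the smoothness of $\Phi$, which we check first.

The measure $\Omega$ is a product of nonnegative powers of the $|z_\alpha|$ and a smooth form, and $\mu_w$ is smooth on $W$. The singular terms in \eqref{logform} do not depend on $w$. After a partition of unity we may therefore differentiate in $w$ under the integral sign. This shows that $\Phi$ is smooth on $\U$.

In the same way, $\int\Psi(g-\ell)\,d\mu_w$ is smooth in $(w,\ell)$ for the functions $g$ of Proposition \ref{propL}. Then $\ell_s[g]$ and $\Lambda_s[g]$ are smooth by the implicit function theorem. For $G$, all $c_\alpha$ are nonnegative by Lemma \ref{bounded}(1), so $Q$ is smooth as well.

\begin{proof}[Proof of Lemma \ref{parts}]
We begin with the last assertion. The map $f$ is a submersion on $W$, and $\pi^*\omega$ is bounded by a K\"ahler form of $W$. So $e^{-u}$ is bounded. The function $e^G$ is bounded by Lemma \ref{bounded}(1). Also $u\in L^2(e^udV)$, by \eqref{measures} and \eqref{logform}.

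For any real function $\phi$,
\[
|\nabla\phi|^2\,dV=\sqrt{-1}\,\partial\phi\wedge\bar\partial\phi\wedge\pi^*\omega^m/m! .
\]
For $G$, a term with $c_\alpha>0$ contributes $O(|z_\alpha|^{4c_\alpha-2})$ to $e^{2G}|\nabla G|^2dV$, which is integrable.

For $u$, the coefficient $c_\alpha$ vanishes unless $\{z_\alpha=0\}$ is exceptional for $\pi$. In that case $\pi^*\omega^m$ restricts to zero on $\{z_\alpha=0\}$. Hence $dz_\alpha\wedge d\bar z_\alpha\wedge\pi^*\omega^m=O(|z_\alpha|)$, and $\nabla\log|z_\alpha|^2\in L^2(dV)$.

We now prove the inequality. Let $s_D$ be a section defining $D$, with $|s_D|<1/2$. The function $\log(-\log|s_D|^2)$ belongs to $W^{1,2}(W)$. By truncating it, we obtain cut-off functions $0\le\gamma_j\le1$ which vanish near $D$, increase to $1$ on $X^\circ$, and satisfy $\int|\nabla\gamma_j|^2dV\to0$.

Let $\chi\ge0$ be a test function on $\U$. Since $\nabla\chi$ is horizontal, two integrations by parts give
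\begin{align*}
\int\gamma_j\chi\,h\,dV
&\le-\int\gamma_j\langle\nabla\chi,\nabla\Xi\rangle\,dV-\int\chi\langle\nabla\gamma_j,\xi\rangle\,dV\\
&=\int\gamma_j\,\Xi\,\chi_{\ww}\,e^u\,dV+\int\big\langle\nabla\gamma_j,\ \Xi\,\nabla\chi-\chi\,\xi\big\rangle\,dV .
\end{align*}
The form $\Xi\,\nabla\chi-\chi\,\xi$ is in $L^2(dV)$, so the last integral tends to zero. The function $1+e^u$ is integrable, so Fatou's lemma applies to the left-hand side. Letting $j\to\infty$ and using \eqref{measures}, we obtain the lemma.
\end{proof}

\end{document}
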